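# Crystallization at positive temperature for hard discs with an integrable radial pair potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hard discs in the plane with an explicit, radial, integrable pair potential form a triangular crystal at low positive temperature. The system has a continuum of mutually singular periodic Gibbs measures with Bragg peaks. The tail of the potential may have arbitrarily small amplitude and any decay exponent in $(2,5/2)$. We also give non-radial examples in every dimension.

## 1. Introduction

The positive-temperature crystal problem asks for classical particles in $\mathbb R^d$, with a translation-invariant pair potential, whose equilibrium states are periodic but not translation invariant. Buttà and Lebowitz [2] noted that no example had been proved for $d>1$; see also [3]. The best results known to me are the following.

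- **Zero temperature.** Crystalline ground states were obtained by Sütő [1], Theil [4] and Cohn et al. [5], and in the recent preprints [6, 7].
- **Other settings.** Kunz [8] proved periodicity for one-dimensional jellium, whose potential is not integrable. Ordering or phase transitions are known for specially shaped molecules [9], for discs with an imposed lattice structure [10], and in the hyperbolic plane [11].
- **Continuum phase transitions.** The pair potential of [12] gives a liquid–vapor transition but is not translation invariant. The preprint [13] gives a singularity of the free energy for a radial potential in $\mathbb R^3$ that is $O(r^{-3-1/32})$. Neither statement concerns spatial order.
- **Abstract existence.** Israel's convexity method [14] produces long-range order for some summable interactions, but gives no formula or decay rate.
- **Impossibility.** In the plane, a hard core plus a continuous tail that is $O(r^{-4-\epsilon})$ has only translation-invariant Gibbs measures [15, 16].

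A *configuration* is a set $X\subset\mathbb R^2$ with all distances at least $1$. The triangular lattice of spacing $1$ has density $\rho_0=2/\sqrt3$, and its shortest reciprocal vectors have length $K=4\pi/\sqrt3$. Put $s(k)=|k|-K$.

Fix $\sigma\in(\frac12,1)$ and a smooth real radial function $a$, supported in $\{|s|\le1\}$ and nonzero on $\{s=0\}$. In addition to the hard core, the particles interact through the potential $\varphi$ given by
$$\hat\varphi(k)=a(k)^2\,\big||k|-K\big|^{\sigma}.$$
It is smooth and radial. By the asymptotics of $J_0$,
$$\varphi(x)=-\mathrm{const}\cdot|x|^{-3/2-\sigma}\big(\cos(K|x|-\pi/4)+o(1)\big).$$
So the interaction is superstable and integrable outside the core. Gibbs measures are defined by the DLR equations at inverse temperature $\beta$ and activity $e^{\beta\mu}$. Ergodic translation-invariant ones exist by compactness.

**Theorem 1.** *Let $\mu>-\varphi(0)/2$ and $0<\epsilon<1/2$. There is $\beta_0<\infty$, locally uniform in $\mu$, such that the following holds for $\beta\ge\beta_0$. For every ergodic translation-invariant Gibbs measure $P$, there are a rotated copy $\Lambda$ of the triangular lattice and a $\Lambda$-periodic Gibbs measure $P_0$ such that:*

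1. *The translates $P_t$ of $P_0$, for $t\in\mathbb R^2/\Lambda$, are mutually singular, and their average is $P$.*
2. *Each site of $\Lambda$ has a particle within distance $\epsilon$ with $P_0$-probability at least $1-\epsilon$.*
3. *For each of the six shortest reciprocal vectors $k$ of $\Lambda$, almost surely*
$$\lim_{r\to\infty}\frac1{\pi r^2}\Big|\sum_{x\in X,\,|x|\le r}e^{-ik\cdot x}\Big|\ge(1-\epsilon)\rho_0 .$$

Thus translations and rotations are spontaneously broken on an open region of the $(\beta,\mu)$ plane. At small activity the Gibbs measure is unique [17], so there is a fluid–crystal transition. Section 7 treats non-radial potentials in all dimensions. Short-range potentials and radial potentials in $\mathbb R^3$ are not covered.

**Method.** The starting point is Sütő's idea [1]. Take a nonnegative, compactly supported $\hat\varphi$ that vanishes at the nonzero reciprocal vectors, and add a short-range repulsion. The energy is then a positive quadratic form in the deviation from a crystal.

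Here $\hat\varphi$ vanishes with a cusp. Disorder on scale $R$ then costs $R^{2-\sigma}$, which exceeds the cost $O(R)$ of cutting and moving a block. This allows an induction on the range of the interaction. We also use a rigidity estimate in the spirit of Friesecke–James–Müller [18], and Caccioppoli and reverse Hölder arguments borrowed from elliptic regularity [19].

## 2. Set-up

Constants $C$ depend only on $\sigma$, $a$ and a compact range for $\mu$. They never depend on $\beta\ge10$, on lengths, or on the configuration. We write $\operatorname{av}$ for an average, $B_r=B(0,r)$, $\|\cdot\|$ for the $L^2$ norm, and $m(D)$ for a Fourier multiplier. Squares are axis-parallel. Dyadic numbers are $1,2,4,\dots$.

Let $\hat\kappa=a/(\rho_0\,a|_{s=0})$ and $u=u_X=\sum_{x\in X}\kappa(\cdot-x)$. Because of the hard core, $u$ and each of its derivatives are uniformly bounded. If $X$ is a rigid copy of the triangular lattice, Poisson summation shows that $u_X$ has the form
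$$c(x)=2\sum_{j=1}^3\cos K_j\cdot(x-t),\qquad |K_j|=K,\quad K_1+K_2+K_3=0 .$$
We call these functions *crystals*. Once a crystal is chosen, we write $v=u-c$.

**Truncated interactions.** Fix a smooth radial $b$ with $0\le b\le1$, equal to $1$ for $|s|\le2$ and to $0$ for $|s|\ge3$. Let $q(y)=\int q_0(\tau)\sin(\tau y)\,d\tau$, where $0\le q_0\in C_c^\infty(0,1)$ is normalized by $\int_0^\infty q(t)^2t^{-1-\sigma}dt=1$. For $0<L\le\infty$ put
$$M_t=\big(b\,q(ts)\big)(D),\qquad \Omega_L=\int_0^L(t^{-\sigma}-L^{-\sigma})\,M_t^2\,\frac{dt}t .$$
The symbol of $\Omega_L$ is $b^2\omega_L(s)$, where $\omega_\infty=|s|^\sigma$. We have $\Omega_Lc=0$ for every crystal. For $\ell\le L$,
$$0\le\omega_L-\omega_\ell\le C\ell^{-\sigma},\qquad \omega_\ell-\omega_{\ell/2}\ge C^{-1}\ell^{-\sigma}\min(1,\ell^2s^2).\tag{1}$$
For finite $Y$ let
$$H_L(Y)=\langle u_Y,\Omega_Lu_Y\rangle-\nu|Y| .$$
After multiplying $\beta$ by a constant, $H_\infty$ is our grand-canonical Hamiltonian, with $\nu>0$ proportional to $\mu+\varphi(0)/2$. An *$L$-state* is a translation-invariant Gibbs measure for $H_L$ and the hard core. From now on $L$ is dyadic or infinite.

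**Kernels.** For $t\le1$, the kernels of $M_t/t$ are bounded in Schwartz space. For $t\ge1$, the kernels of $M_t$ and $M_t^2$ are $O(|x|^{-\infty})$ on $|x|\ge3t$, by nonstationary phase. Their $L^2$ norms are $O(t^{-1/2})$, so their $L^1$ norms are $O(t^{1/2})$.

Since $\sigma>1/2$, the kernel of $\Omega_L$ has bounded $L^1$ norm. Its mass outside $B_{3L}$ is $O(L^{-\infty})$. Fourier expansion of $\phi$ also gives
$$\|[M_t,\phi]\|_{2\to2}\le Ct\int|p|\,|\hat\phi(p)|\,dp .\tag{2}$$

**Surface errors.** If $Q$ is a square of side $R\ge1$, then $\|u_{X\cap Q}-1_Qu_X\|_1\le CR$, and likewise for derivatives. Changing one of two bounded functions by $O(R)$ in $L^1$ changes $\langle f,\Omega_Lg\rangle$ by $O(R)$. In particular, deleting the particles within bounded distance of $\partial Q$ changes energies by $O(R)$ and partition functions by a factor $e^{O(\beta R)}$. We use these facts without comment.

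Put $d_Q=1+\operatorname{dist}(\cdot,\partial Q)$ and
$$w_Q=d_Q^{-\sigma}(1+d_Q/R)^{-3/2},\qquad w_{Q,L}=w_Q\,1_{\{\operatorname{dist}(\cdot,Q)\le3L\}} .$$
If $Q$ has center $x$, then, since $\sigma<1$,
$$\operatorname{av}_{|z|\le R/8}w_{Q+z}(y)\le CR^{-\sigma}(1+|y-x|/R)^{-3/2-\sigma}.\tag{3}$$

**Lemma 1.** *If $|f|,|g|\le C$, with $f$ supported in $Q$ and $g$ outside $Q$, then*
$$|\langle f,\Omega_Lg\rangle|\le C\int(f^2+g^2)\,w_{Q,L}+CR .$$

*Proof.* The levels $t\le1$ and the kernel tails $|x|\ge3t$ contribute $O(R)$. So at level $t\ge1$ we may replace $f,g$ by their restrictions $f_t,g_t$ to $\{\operatorname{dist}(\cdot,\partial Q)\le3t\}$. For $t\le R$ use $|\langle f_t,M_t^2g_t\rangle|\le C(\|f_t\|^2+\|g_t\|^2)$.

For $t>R$ use the trace bound $\int_{|k|=\rho}|\hat f_t|^2\le CR\|f\|^2$. On each quarter circle, this follows from Cauchy–Schwarz in one coordinate and Plancherel in the other. It gives $\|M_t^2f_t\|\le C(R/t)^{1/2}\|f\|$, and hence
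$$|\langle f_t,M_t^2g_t\rangle|\le C(t/R)^{1/2}\|f\|^2+C(R/t)^{3/2}\|g_t\|^2 .$$
Integrate these bounds against $t^{-1-\sigma}dt$ over $[1,L]$. ∎

## 3. A rigidity estimate

This section is deterministic. Define
$$\Phi_r(x)=\min_c\operatorname{av}_{B(x,r)}(u-c)^2,\qquad \alpha_r(x)=\min_h\operatorname{av}_{B(x,r)}(u-h)^2,$$
where $c$ ranges over crystals and $h$ over solutions of the Helmholtz equation $(\Delta+K^2)h=0$ in $B(x,r)$. Define also
$$\delta(x)^2=\min_c\int\frac{(u-c)^2(y)}{(1+|x-y|)^{10}}\,dy,\qquad e_r(x)=\alpha_r(x)+\operatorname{av}_{B(x,r)}\delta^2+\frac1r .$$
If $B(x',r')\subset B(x,r)$, then $e_{r'}(x')\le(r/r')^2e_r(x)$. Our aim is to bound $\Phi$ by $e$, uniformly in the scale.

Let $\psi_r=\psi_1(\cdot/r)$, where $0\le\psi_1\le1$ is smooth, equals $1$ on $B_2$, and is supported in $B_3$. We use five facts.

**(F1)** If $c'$ attains $\delta(x)$ and $m$ is Schwartz, then $|m(D)(u^n-c'^n)(x)|\le C_m\delta(x)$ for $n\le3$. Taking $m=b$ gives $|u-c'|(x)\le C\delta(x)$.

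**(F2)** If $h$ solves the Helmholtz equation in $B_{4r}$ with $r\ge1$, then $\|(1+r|s|)^2\widehat{\psi_rh}\|\le C\|h\|_{L^2(B_{4r})}$. Indeed, every term of $(\Delta+K^2)^2(\psi_rh)$ has at least two derivatives on $\psi_r$, and interior estimates bound the derivatives of $h$. The same holds for $\psi_r^2$ and for Fourier series.

**(F3)** If $\alpha_r$ is formed from a band-limited $f\in L^2$ in place of $u$, then $\int\alpha_r\le C\int\min(1,r^2s^2)|\hat f|^2$. To see this, take $h(x+z)=(e^{iKz\cdot D/|D|}f)(x)$ and apply Plancherel in $x$.

**(F4)** If $B'\subset B$ are discs of comparable radii, then $\sup_B|c-c'|^2\le C\operatorname{av}_{B'}|c-c'|^2$ for all crystals $c,c'$. This follows by applying the Turán–Nazarov inequality [20] along lines. That inequality says that a sum $p$ of at most $12$ exponentials with real frequencies satisfies $\sup_I|p|\le(C|I|/|E|)^{11}\sup_E|p|$ for each measurable subset $E$ of an interval $I$.

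**(F5)** If $\xi,\zeta$ are vector fields with Fourier support in $|p|\le1/10$, then
$$\langle m(D)(\xi\cdot\nabla c),\zeta\cdot\nabla c\rangle=\frac1{4\pi^2}\sum_{j,\pm}\int m(\pm K_j+p)\,(K_j\cdot\hat\xi)\,\overline{(K_j\cdot\hat\zeta)}\,dp .$$
For each such $p$, at least two indices $j$ satisfy $|s(K_j+p)|\ge|p|/3$, and any two $K_j$ span the plane. Always $|s(\pm K_j+p)|\le|p|$.

Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ near $0$ and supported in $|p|\le1/10$. Given $c$, set $Y_jf=\chi(D)(e^{-iK_j\cdot(x-t)}f)$. For another crystal $c'$, whose wave vectors $K'_j$ are the $K_j$ rotated by at most $\pi/6$,
$$c'(x)=2\sum_j\cos\big(K_j\cdot(x-t)+\vartheta_j\big),\qquad Y_j(c'-c)(x)=\tau e^{i\vartheta_j}-1 .\tag{4}$$
Here $\vartheta_j=\vartheta_j(x)$ satisfy $\sum_j\vartheta_j=0$, and $\tau=\chi(K_j'-K_j)$ does not depend on $j$.

**Lemma 2.** *For every crystal $c$ and every $r\ge1$,*
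$$\operatorname{av}_{B_r}v^4\le C\big(\operatorname{av}_{B_{4r}}v^2\big)^2+Ce_{4r}(0).$$

*Proof.* In (4), $|\tau e^{i\vartheta_j}-1|$ is comparable to $1-\tau+|e^{i\vartheta_j}-1|$. Since $\sum\vartheta_j=0$, any two of these numbers control the third. With (F1), this gives $|v|\le C\operatorname{median}_j|Y_jv|+C\delta$.

Let $h$ be the orthogonal projection of $v$ onto Helmholtz solutions in $B_{4r}$, and let $\psi=\psi_r$. Since $v$ is bounded, on $B_r$ we have
$$v^4\le C\sum_{i<j}|Y_i(\psi h)Y_j(\psi h)|^2+C\sum_j|Y_j(\psi(v-h))|^2+C\delta^2+C/r .$$
For $k$ near $K_i$ and $p-k$ near $K_j$, the map $k\mapsto(s(k),s(p-k))$ is uniformly bi-Lipschitz. Over this region,
$$\int(1+r|s(k)|)^{-2}(1+r|s(p-k)|)^{-2}\,dk\le Cr^{-2}.$$
Cauchy–Schwarz and (F2) now give the usual transversal bilinear estimate
$$\|Y_i(\psi h)Y_j(\psi h)\|^2\le Cr^{-2}\|v\|_{L^2(B_{4r})}^4 .$$
Integrating the pointwise bound over $B_r$ proves the lemma. ∎

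**Lemma 3.** *Let $R\ge1$, $f=\psi_Rv$ and $W=\int_{B_{4R}}(v^4+\delta^2)+R$. There is a real vector field $\xi$, with Fourier support in $|p|\le1/10$ and $\|\xi\|_n\le C\|f\|_n$ for $n=2,4,\infty$, such that $\|f-\xi\cdot\nabla c\|^2\le CW$. Moreover, for $1\le r\le R$,*
$$\int_{B_R}\Phi_r\le C\int\min(1,r^2|p|^2)|\hat\xi|^2+CW .\tag{5}$$

*Proof.* Define $\xi$ by $K_j\cdot\xi=\operatorname{Im}\big(Y_jf-\frac13\sum_iY_if\big)$. Put $V(x)^2=\int v(y)^2(1+|x-y|)^{-10}dy$, so that $\delta\le V$.

Let $c'$ attain $\delta(x)$. Then $\|c-c'\|_{L^2(B(x,1))}\le CV(x)$. The crystals form a compact embedded three-manifold in $L^2(B(x,1))$. Hence in (4) we have $\vartheta_j=O(V)$ modulo $2\pi$, and $1-\tau=O(V^2)$.

Taylor expansion and (F1) give $|f-\xi\cdot\nabla c|\le C\psi_R(V^2+\delta)$, apart from commutators of $\chi(D)$ with $\psi_R$, which are $O(1)$ in $L^2$. This proves the first estimate.

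For $x\in B_R$ and $y\in B(x,r)$,
$$u(y)-c(y+\xi(x))=(\xi(y)-\xi(x))\cdot\nabla c(y)+(f-\xi\cdot\nabla c)(y)+O(|\xi(x)|^2).$$
Square, integrate and apply Plancherel to obtain (5). ∎

**Lemma 4.** *Along any sequence of configurations and radii $R$ with $e_{4R}(0)\to0$, we have $\Phi_R(0)\to0$.*

*Proof.* We pass to subsequences freely. By (F1),
$$b(D)u^2=2u+O(\delta),\qquad \chi(D)u^2=6+O(\delta),\qquad \chi(D)u^3=12+O(\delta).\tag{6}$$

*Step 1: few frequencies matter.* Let $\psi=\psi_R$. Use Fourier series on the square of side $8R$, with normalized norms. Fix $N$, and let $\Pi$ project onto $|s|\le N/R$. By (F2), $\|(1-\Pi)\psi^ju\|\le CN^{-2}+o(1)$ for $j=1,2$.

Let $F=\Pi(\psi u)$. Let $F'$ be the sum of those terms of $\Pi(\psi^2u)$ whose coefficients have modulus at most $N^{-3}$. By (6),
$$2\|F'\|^2+o(1)=\langle F',(\psi u)^2\rangle=\langle F',F^2\rangle+\langle F'F,\psi u-F\rangle+\langle F'\psi u,\psi u-F\rangle .$$
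By transversality, a frequency with $|s|\le3$ is a sum of two frequencies of $\Pi$ in at most $CN^2$ ways. So the first term is $O(N^2N^{-3})$. The second is $O(N\cdot N^{-2})+o(1)$, because $\psi u$ has spectrum in $|s|\le3$ up to a uniform error $O(R^{-\infty})$. The third is $O(N^{-2})+o(1)$.

Therefore $\psi^2u$ is within $CN^{-1/2}+o(1)$ of a sum of $O(N^6)$ terms with $|s|\le N/R$.

*Step 2: one hexagon.* A diagonal argument gives countably many sequences $k_i$, closed under negation, with $|k_i|=K$ and $R|k_i-k_j|\to\infty$ for $i\ne j$, such that each frequency found in Step 1 stays within $O(1/R)$ of some $k_i$.

Let $A_i$ be the weak limit on $B_2$ of $u(Ry)e^{-iRk_i\cdot y}$. It is bounded. By asymptotic orthogonality, finite sums $\sum A_i(y)e^{iRk_i\cdot y}$ approximate $u(Ry)$ in $L^2(B_2)$ with arbitrarily small limiting error. Testing the Helmholtz equation against $\phi(x/R)e^{-ik_i\cdot x}$ shows that $A_i$ is constant in the direction $\lim k_i$.

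Call $T=\{i,j,l\}$ a *triangle* if $R(k_i+k_j+k_l)$ converges. We may assume that it diverges in norm otherwise. Each index lies in at most one triangle. From (6), almost everywhere,
$$\sum_i|A_i|^2=6,\qquad 12\le6\sum_T\prod_{i\in T}|A_i| .$$
For the second statement, approximate one factor of $u^3$ first, and then the other two.

Put $m_T=\sum_{i\in T}|A_i|^2$. The opposite triangle is disjoint from $T$ and has the same mass, so $m_T\le3$. Hence
$$12\le6\sum_T(m_T/3)^{3/2}\le2\sum_Tm_T\le12 .$$
Equality forces $|A_i|=1_{E_T}$ for all $i\in T$, for some set $E_T$. This indicator is constant in two independent directions, so it is constant. Thus one triangle, say $\{1,2,3\}$, and its opposite have $|A_i|=1$, and all other $A_i$ vanish.

*Step 3: the phases.* The limit of $u^3$ now gives $A_1A_2A_3e^{ip\cdot y}=1$, where $p=\lim R(k_1+k_2+k_3)$. For small $z$ parallel to $\lim k_2$, the function $A_1(y+z)\overline{A_1(y)}$ is constant in both directions $\lim k_1$ and $\lim k_3$, so it is constant. It follows that $A_1$ is an exponential. The same argument applies to $A_2$ and $A_3$.

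So $A_j=A_j(0)e^{ip_j\cdot y}$, with $p_j\perp\lim k_j$, $\ p+\sum p_j=0$ and $\prod A_j(0)=1$. The vectors $k_j+p_j/R$ have lengths $K+o(1/R)$ and sum $o(1/R)$. They are therefore within $o(1/R)$ of the wave vectors of a crystal, and $\Phi_R(0)\to0$. ∎

**Proposition 5.** *For all $x$ and all $r\ge1$, $\ \Phi_r(x)\le Ce_{128r}(x)$.*

*Proof.* We first show that for every $\theta>0$ and $R\ge1$,
$$\Phi_R(0)\le\theta\,\Phi_{16R}(0)+C_\theta\,e_{64R}(0).\tag{7}$$
Otherwise there is a sequence with $\Phi_R(0)>\theta\lambda$ and $e_{64R}(0)=o(\lambda)$, where $\lambda=\Phi_{16R}(0)$. By Lemma 4, $\lambda\to0$. Let $c$ attain $\lambda$, and rotate so that its wave vectors are fixed.

Lemma 2 gives $W=o(\lambda R^2)$ in Lemma 3. Hence $\xi\cdot\nabla c=\psi_Rh+o(\sqrt\lambda R)$ in $L^2$, where $h$ solves the Helmholtz equation in $B_{4R}$. By (F2) and (F5),
$$\int_{|p|>N/R}|\hat\xi|^2\le(CN^{-4}+o(1))\lambda R^2 .$$
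So a subsequence of $\lambda^{-1/2}\xi(R\,\cdot)$ converges in $L^2(B_2)$ to some $\xi_*$. Testing the Helmholtz equation as before gives $(K_j\cdot\nabla)(K_j\cdot\xi_*)=0$ for $j=1,2,3$. Thus the symmetric gradient of $\xi_*$ vanishes, and $\xi_*$ is an infinitesimal rigid motion. Moving $c$ by the corresponding small rigid motion gives $\Phi_R(0)=o(\lambda)$. This contradiction proves (7).

Next, apply (F4) along chains of overlapping discs of radius $R/2$. This gives $\Phi_{16R}(x)\le C\sup_{|y-x|\le17R}\Phi_{R/2}(y)$. With $\theta$ small, (7) becomes
$$\Phi_R(x)\le\tfrac18\sup_{|y-x|\le17R}\Phi_{R/2}(y)+Ce_{64R}(x).$$
Iterate from $R=r$ until the radius is below $1$. All discs stay inside $B(x,128r)$. The $j$th error term is at most $C8^{-j}4^je_{128r}(x)$, and the final remainder is $O(1/r)$. ∎

## 4. Estimates for Gibbs measures

Let $dY$ be the measure $\sum_n\frac1{n!}dx_1\cdots dx_n$, restricted to hard-core configurations. With $S$ a large square, define
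$$F_L(m)=-\lim_{S\uparrow\mathbb R^2}\frac1{\beta|S|}\log\int_{Y\subset S}\exp\Big(-\beta H_L(Y)-\beta m\int_S(u_Y-c)^2\Big)dY .$$
The interaction is periodic and summable, with a hard core. So the limit exists along all van Hove sequences by the standard argument [17], and therefore does not depend on $c$. It is nondecreasing in $L$ and $m$, and concave in $m$.

The quantity that we control by induction is
$$G_L=L^\sigma\big(F_L(L^{-\sigma})-F_L(0)\big).$$
By (1), $F_L(m)\le F_\ell(m+C\ell^{-\sigma})$ for $\ell\le L$. Concavity then gives
$$F_L(m)-F_\ell(0)\le C(m+\ell^{-\sigma})\,G_\ell .\tag{8}$$

In an $L$-state, the law of $X\cap S$ has density at most $e^{o(|S|)}$ with respect to the free-boundary Gibbs measure. So Jensen's inequality gives, for bounded $U=U_S$,
$$-\beta^{-1}\log\int_{Y\subset S}e^{-\beta(H_L+U)}dY\le|S|F_L(0)+\mathbb EU(X\cap S)+o(|S|).\tag{9}$$
Take $U=H_\ell-H_L$ with dyadic $\ell<L$. By (1), (8) and (F3), $\mathbb E\alpha_r\le C(1+r/\ell)^2G_\ell$. Proposition 5 then yields
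$$\mathbb E\Phi_r\le C(1+r/\ell)^2G_\ell+C\,\mathbb E\delta^2+C/r .\tag{10}$$

**Lemma 6.** *There is $\varepsilon(\beta)>0$, tending to $0$ as $\beta\to\infty$, such that $G_L\le L^\sigma\varepsilon(\beta)$ for finite $L$. Moreover, every $L$-state with $L\le\infty$ has density at least $\rho_0-\varepsilon(\beta)$ and satisfies $\mathbb E\delta^2+\mathbb E(\Omega_Lu)^2\le\varepsilon(\beta)$.*

*Proof.* Every Voronoi cell of a configuration has area at least $1/\rho_0$, with equality only for the regular hexagon [21]. Hence $F_L(0)\ge-\nu\rho_0-1/\beta$.

For an upper bound, tile the plane by squares of side $\beta$. In each square, keep the lattice points of $c$ at distance at least $2$ from the boundary, and dilate them about the center by $1+\beta^{-2}$. Let each point move in a disc of radius $\beta^{-2}/2$. These configurations have $\operatorname{av}v^2\le C/\beta$, so $F_L(1)\le-\nu\rho_0+C\beta^{-1}\log\beta$. This bounds $G_L$.

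By (9) with $U=-H_L$, an $L$-state of density $\rho$ satisfies
$$\mathbb E[u\,\Omega_Lu]+\nu(\rho_0-\rho)\le C\beta^{-1}\log\beta .$$
Also $\Omega_L^2\le C\Omega_L$. Finally, any weak limit of such states as $\beta\to\infty$ has density $\rho_0$, so it is carried by triangular lattices. The function $\delta(0)^2$ is continuous and vanishes on them. ∎

For a square $Q$ of side $R\ge2$, a crystal $c$ and $Y\subset Q$, put $f_Y=1_Q(u_Y-c)$ and
$$E_L(Y)=\langle f_Y,\Omega_Lf_Y\rangle-\nu|Y|,\qquad \mathcal B(Y)=\int f_Y^2w_Q,$$
$$F_L(Q,c)=-\beta^{-1}\log\int_{Y\subset Q}e^{-\beta(E_L+C_0\mathcal B)}dY .$$
Here $C_0$ is a fixed, sufficiently large constant.

**Lemma 7.** $\ R^2F_L(R^{-\sigma})-CR\le F_L(Q,c)\le R^2F_L(CR^{-\sigma})+CR$.

*Proof.* In each cell of a grid of side $R+4$, place a translate $Q_i$ of $Q$ by a period of $c$, at distance at least $1$ from the cell boundary. On $Q_j$ we have $R^{-\sigma}+\sum_iw_{Q_i}\le Cw_{Q_j}$. So Lemma 1 gives, for $Y\subset S$ and $Y_i=Y\cap Q_i$,
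$$\Big|H_L(Y)-\sum_iE_L(Y_i)\Big|+R^{-\sigma}\int_S(u_Y-c)^2\le\sum_i\big(C_0\mathcal B(Y_i)+CR\big)+o(|S|).$$
Restricting the integral that defines $F_L(R^{-\sigma})$ to $Y\subset\bigcup Q_i$ proves the first inequality.

Conversely, integrate out the particles in the gaps. This shows that $(R+4)^{-2}(F_L(Q,c)-CR)$ is at most the free energy density of
$$H_L+2C_0\int(u_Y-c)^2w,\qquad w=\sum_i1_{Q_i}w_{Q_i}.$$
The same holds when $w$ is shifted by any period of $c$. The average of these shifts over periods of length at most $R$ is at most $CR^{-\sigma}$. Since the free energy is concave and increasing in $w$, the second inequality follows. ∎

**Lemma 8 (realigning blocks).** *In every $L$-state, for dyadic $16\le r\le L<\infty$,*
$$G_L\le C(L/r)^\sigma\,\mathbb E\Phi_r+CL^\sigma/r .$$

*Proof.* Tile $S$ by squares $Q$ of side $\ell=r/8$. For each $Q$, fix a net of at most $\ell^C$ crystals that approximates every crystal to within $1/\ell$ on the support of $w_{Q,\ell}$. For $u=u_Y$, let $c_Q$ minimize $\int(u-c)^2w_{Q,\ell}$ over this net, with minimum $U_Q$.

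Put $f_Q=1_Q(u-c_Q)$ and $f=\sum f_Q$. By positivity,
$$\langle u,\Omega_Lu\rangle\ge\langle u,\Omega_\ell u\rangle\ge\langle f,\Omega_\ell(2u-f)\rangle=\sum_Q\big\langle f_Q,\Omega_\ell\big(2(u-c_Q)-f\big)\big\rangle .$$
On $Q$, the function $2(u-c_Q)-f$ equals $f_Q$. So Lemma 1 and (1) give
$$H_L(Y)+C\sum_Q(U_Q+\ell)\ge\sum_Q(E_L+C_0\mathcal B)(Y\cap Q),$$
where each term on the right is formed with $c_Q$. Sum over the choices of $(c_Q)$, and apply Lemma 7 and (9). This yields
$$F_L(\ell^{-\sigma})\le F_L(0)+C\ell^{-2}\,\mathbb E\min_c\int(u-c)^2w_{Q,\ell}+C/\ell .$$
The expectation is unchanged when $Q$ is shifted. Average over shifts using (3), and take for $c$ the best crystal on the concentric disc of radius $r$. This bounds the expectation by $C\ell^{2-\sigma}\mathbb E\Phi_r$. Finally, $F_L(L^{-\sigma})\le F_L(\ell^{-\sigma})$. ∎

**Lemma 9 (Caccioppoli inequality).** *Suppose $G_\ell\le\eta$ for all dyadic $\ell<L<\infty$, and fix an $L$-state. For each dyadic $2\le R\le L$ there is a stationary field $\Xi_R\ge0$ with $\mathbb E\Xi_R\le CR^{\sigma-1}$ and the following property. For all $x$, all crystals $c$ and all dyadic $\ell<R$,*
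$$\sum_{\substack{\ell<r\le R\\ r\ \mathrm{dyadic}}}\Big(\frac Rr\Big)^{\sigma}\operatorname{av}_{B(x,R)}\alpha_r\le C\sup_{R\le\rho\le10L}\operatorname{av}_{B(x,\rho)}v^2+C\eta\Big(\frac R\ell\Big)^\sigma+\operatorname{av}_{B(x,R)}\Xi_R .$$

*Proof.* Let $Q$ have side $8R$ and center $z$, and fix $c$. Condition on $X'=X\setminus Q$. Put $g=1_{Q^c}(u_{X'}-c)$ and $J=C_0\int g^2w_{Q,L}$.

Since $\Omega_Lc=0$, the conditional energy of $Y=X\cap Q$ is $E_L(Y)+2\langle f_Y,\Omega_Lg\rangle+O(R)$, up to a term independent of $Y$. By Lemma 1, the cross term has modulus at most $C_0\mathcal B+J+CR$. Use this in both the Boltzmann weight and its normalization. The conditional density of $Y$ is then at most
$$\exp\big(-\beta[E_L-C_0\mathcal B-F_L(Q,c)-2J-CR]\big).$$
Define
$$\Delta=\langle1_Qv,(\Omega_L-\Omega_\ell)1_Qv\rangle-2C_0\int v^2w_{Q,L}.$$
Up to $O(R)$, this equals $E_L-E_\ell-2C_0\mathcal B-2J$. Hence, by Lemma 7 and (8),
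$$\beta^{-1}\log\mathbb Ee^{\beta\Delta}\le F_L(Q,c)-F_\ell(Q,c)+CR\le C\eta R^2\ell^{-\sigma}+CR .$$

Choose a constant $N\ge4$ so that $w_Q$ has mass $O(R)$ outside $B(z,R^N)$. A net of $R^C$ crystals approximates every crystal to within $1/R$ on that disc, and so approximates $\Delta$ to within $O(R)$. A union bound shows that
$$\Delta^*(z)=\sup_{c,\ell}\big(\Delta-C\eta R^2\ell^{-\sigma}\big)_+$$
has expectation $O(R)$. Set $\Xi_R=CR^{\sigma-2}(\Delta^*+R)$.

If $z\in B(x,R)$, then $b(D)(1_Qv)=v+O(R^{-\infty})$ on $B(x,2R)$. Also $u$ and $v$ have the same $\alpha_r$. By (1) and (F3), the left side in the lemma is therefore at most
$$CR^{\sigma-2}\langle1_Qv,(\Omega_L-\Omega_\ell)1_Qv\rangle+CR^{\sigma-1}.$$
Insert the definition of $\Delta^*$ and average over $z\in B(x,R)$, using (3). The weights involved are supported in $B(x,10L)$. ∎

**Lemma 10 (balance of forces).** *Let $\mathcal F=(\Omega_Lu)\nabla u$. Let $\phi$ be deterministic and supported in a disc of radius $r\ge1$, with $|\phi|+r|\nabla\phi|\le C$. Then in every $L$-state,*
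$$\mathbb E\Big|\int\phi\,\mathcal F\Big|\le Cr^{(3-\sigma)/2}.$$

*Proof.* We first treat $1_Q$ in place of $\phi$, where $Q$ has side $R\ge2$. Let $Y=X\cap Q$. Let $X'$ be the part of $X$ outside the concentric square of side $R+4$. For $|z|\le1$ put $I(z)=2\langle u_{Y+z},\Omega_Lu_{X'}\rangle$.

The configuration $Y+z$ is compatible with $X'$ and has the same internal energy as $Y$. So the DLR equation gives $\mathbb Ee^{\beta(I(0)-I(z))}\le e^{C\beta R}$. Hence $\mathbb E(I(0)-I(z))_+\le CR$.

We have $I=2J+O(R)$, where $J(z)=\langle1_Q\,u(\cdot-z),\Omega_L(1_{Q^c}u)\rangle$. Lemma 1 gives $|\nabla^2J|\le CR^{2-\sigma}$. Take $z$ of length $R^{(\sigma-1)/2}$ in the four coordinate directions. Taylor's formula gives $\mathbb E|\nabla J(0)|\le CR^{(3-\sigma)/2}$. Since $\langle\nabla u_Y,\Omega_Lu_Y\rangle=0$, we also have $\nabla J(0)=-\int_Q\mathcal F+O(R)$. This proves the bound for squares.

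Up to $O(1/r)$, a general $\phi$ is a sum over dyadic $2\le R\le2r$ of functions of size $O(R/r)$ that are constant on grid squares of side $R$. The resulting bounds $C(r/R)R^{(3-\sigma)/2}$ sum as claimed. ∎

## 5. Induction on the range

**Proposition 11.** *For every sufficiently small $\eta>0$ there is $\beta_0$ such that $G_L\le\eta$ for all dyadic $L$ and all $\beta\ge\beta_0$.*

Assume $G_\ell\le\eta$ for all dyadic $\ell<L$, and fix an $L$-state. Let $\mathcal N$ denote any nonnegative random variable whose expectation tends to $0$ as $L,\beta\to\infty$, uniformly in the state, with all other parameters fixed.

Let $R_0$ be a dyadic number comparable to $\min(L,1/\varepsilon(\beta))^{1/20}$. Put $Z=\Phi_{32L}(0)$, and let $c$ attain this minimum. By (10) with $\ell=L/2$,
$$\mathbb EZ\le C\eta+o(1).\tag{11}$$
We write $\mathcal M$ for the Hardy–Littlewood maximal operator.

**Lemma 12 (reverse Hölder inequality).** *For each $\theta\in(0,1)$ there is $\lambda_\theta>0$ such that, if $\eta\le\lambda_\theta$, then on the event $Z\le\lambda_\theta$,*
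$$L^{-2}\int_{B_{13L}}v^4\le\theta Z+\mathcal N .$$

*Proof.* Let $N$ be a large dyadic number, $\lambda=N^{-3}$, and $\lambda_\theta=2^{-16}N^{-4}$. For $x\in B_{13L}$, let $R(x)$ be the largest dyadic $R\ge R_0$ with $\operatorname{av}_{B(x,R)}(1_{B_{32L}}v^2)>\lambda$, if there is one. Then $R(x)\le L/8$.

If there is none, apply (F4) on $B(x,R_0)$ to $c$ and the crystal attaining $\delta(x)$. This gives $v(x)^2\le C\lambda+CR_0^8\delta(x)^2$. Such points contribute at most $C\lambda Z+\mathcal N$.

For the other points, Vitali's lemma gives disjoint discs $B(x_i,R_i)$, with $R_i=R(x_i)$, such that the discs $B(x_i,4R_i)$ cover them. Put $B_i=B(x_i,8R_i)$ and $r_i=8R_i/N$. Then
$$\lambda\sum_i|B_i|\le CL^2Z,\qquad \operatorname{av}_{B(x_i,\rho)}v^2\le4\lambda\quad(8R_i\le\rho\le10L).$$
Lemma 9, with $R=8R_i$ and $\ell=r_i/2$, gives
$$\operatorname{av}_{B_i}\alpha_{r_i}\le CN^{-\sigma}\lambda+C\eta+\operatorname{av}_{B_i}\Xi_{8R_i}.$$
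On $B_i$, the function $y\mapsto\operatorname{av}_{B(y,r_i)}v^2$ is at most $CN^2\lambda$ and has mean at most $C\lambda$. Apply Lemma 2 on $B(y,r_i/4)$ and integrate over $y\in B_i$:
$$\int_{B(x_i,4R_i)}v^4\le C\big(N^2\lambda^2+N^{-\sigma}\lambda+\eta+N/R_0\big)|B_i|+C\int_{B_i}(\Xi_{8R_i}+\delta^2).$$

The first term sums to at most $L^2(CN^{-\sigma}Z+\mathcal N)$. Discs $B_i$ of equal radius have bounded overlap, so the $\Xi$ terms sum to at most $C\sum_{R_0\le R\le L}\int_{B_{14L}}\Xi_R=L^2\mathcal N$. By disjointness and the $L^2$ maximal inequality,
$$\sum_i\int_{B_i}\delta^2\le C\int_{B_{14L}}\mathcal M(1_{B_{14L}}\delta^2)\le CL\Big(\int_{B_{14L}}\delta^4\Big)^{1/2}=L^2\mathcal N .$$
Choose $N$ large in terms of $\theta$. ∎

**Lemma 13 (improved decay).** *Under the same assumptions and on the same event, for $1\le r\le L$,*
$$\operatorname{av}_{B_L}\Phi_r\le C\big((r/L)^{2\sigma}+\sqrt\theta\big)Z+\mathcal N .$$

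*Proof.* Write $\Omega=\Omega_L$, $\psi=\psi_L$, $\tilde v=\psi_{4L}v$ and $f=\psi v=\psi\tilde v$. Lemma 3 gives $f=\xi\cdot\nabla c+g$. By Lemma 12 and the identity $v=b(D)v$,
$$\|\tilde v\|^2+\|\xi\|^2\le CL^2Z,\qquad W+\|g\|^2+\|\xi\|_4^4+\|\nabla\tilde v\|_4^4\le CL^2(\theta Z+\mathcal N).\tag{12}$$

*Linear part.* Take a smooth radial $\varpi$, supported in $\frac14\le|p|\le1$, with $\sum_{\ell\in2^{\mathbb Z}}\varpi(\ell p)^2=1$. For dyadic $\ell\le L$ put $\xi_\ell=\varpi(\ell D)\xi$ and $\zeta_\ell=\varpi(\ell D)\xi_\ell$. By (F5) and (1),
$$\|\xi_\ell\|^2\le C\ell^\sigma\langle\Omega(\xi\cdot\nabla c),\zeta_\ell\cdot\nabla c\rangle,\qquad \ell^\sigma|\langle\Omega g,\zeta_\ell\cdot\nabla c\rangle|\le g_\ell\|\xi_\ell\|,$$
where $\sum_\ell g_\ell^2\le C\|g\|^2$. By (2), $\|[\Omega,\psi]\|_{2\to2}\le CL^{-\sigma}$. Consequently
$$\|\xi_\ell\|^2\le CT_\ell+Cg_\ell^2+C(\ell/L)^{2\sigma}L^2Z,\qquad T_\ell:=\ell^\sigma|\langle\psi\,\Omega\tilde v,\zeta_\ell\cdot\nabla c\rangle| .\tag{13}$$
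We claim that
$$\sum_{\ell\le L}T_\ell\le CL^2(\sqrt\theta Z+\mathcal N).\tag{14}$$

On the support of $\psi$ we have $\Omega\tilde v=\Omega u+O(L^{-\infty})$. Since $\zeta_\ell$ is bounded, Lemma 6 shows that the terms $\ell<R_0$ contribute $L^2\mathcal N$. For $\ell\ge R_0$ use
$$\psi(\Omega\tilde v)\nabla c=\psi\mathcal F-\psi(\Omega\tilde v)\nabla\tilde v+O(\psi L^{-\infty}).$$
Let $\phi_1$ be a smooth radial probability density supported in $B_1$, and put $\phi_\ell=\ell^{-2}\phi_1(\cdot/\ell)$. Then $\zeta_\ell=\phi_\ell*\tilde\xi_\ell$, where $\tilde\xi_\ell=(\varpi^2/\hat\phi_1)(\ell D)\xi$ is bounded.

By Lemma 10, $\mathbb E\,\ell^\sigma\|\phi_\ell*(\psi\mathcal F)\|_1\le CL^2\ell^{(\sigma-1)/2}$. So the terms containing $\mathcal F$ also contribute $L^2\mathcal N$.

*Quadratic part.* Fix $x$. Put $\phi=\ell^2\phi_\ell(x-\cdot)\psi$ and $B=B(x,4\ell)$. For $t\ge\ell$,
$$|\langle M_t^2\tilde v,\phi\nabla\tilde v\rangle|\le C\|M_t^2\tilde v\|_{L^2(B)}\|\nabla\tilde v\|_{L^2(B)} .$$
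For $t<\ell$, integration by parts gives
$$\langle M_t^2\tilde v,\phi\nabla\tilde v\rangle=\langle M_t\tilde v,[M_t,\phi]\nabla\tilde v\rangle-\tfrac12\int(M_t\tilde v)^2\nabla\phi .$$
By (2), the kernel decay and the boundedness of $\tilde v$, this has modulus at most
$$C(t/\ell)\|M_t\tilde v\|_{L^2(B)}\|\nabla\tilde v\|_{L^2(B)}+C\min(t,1)\,\ell .$$
Integrating over $t$, we obtain
$$\ell^\sigma\big|\phi_\ell*(\psi(\Omega\tilde v)\nabla\tilde v)\big|\le Ca_\ell\,\mathcal M(|\nabla\tilde v|^2)^{1/2}+C\ell^{\sigma-1}1_{B_{4L}},$$
where
$$a_\ell(x)=\int_0^\infty\min\big((t/\ell)^{1-\sigma},(\ell/t)^\sigma\big)\Big(\operatorname{av}_{B(x,4\ell)}\big[(M_t\tilde v)^2+(M_t^2\tilde v)^2\big]\Big)^{1/2}\frac{dt}t .$$
Cauchy–Schwarz and Plancherel give $\sum_\ell\|a_\ell\|^2\le C\int_0^\infty\|M_t\tilde v\|^2\,dt/t\le C\|\tilde v\|^2$. Hölder's inequality, the $L^4$ Littlewood–Paley inequality and the maximal inequality then yield
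$$\sum_\ell\int|\tilde\xi_\ell|\,a_\ell\,\mathcal M(|\nabla\tilde v|^2)^{1/2}\le C\|\xi\|_4\,\|\tilde v\|\,\|\nabla\tilde v\|_4 .$$
By (12), this is at most $CL^2(\sqrt\theta Z+\mathcal N)$. The terms $\ell^{\sigma-1}$ contribute $O(L^2R_0^{\sigma-1})$. This proves (14).

Finally,
$$\int\min(1,r^2|p|^2)|\hat\xi|^2\le C\sum_{\ell\le L}\min(1,r^2/\ell^2)\|\xi_\ell\|^2+C(r/L)^2\|\xi\|^2 .$$
Insert (12)–(14), use $2\sigma<2$, and apply (5). ∎

*Proof of Proposition 11.* Let $n$ be an integer, to be chosen. Put $\theta=4^{-n}$, and let $\eta\le2^{-n}\lambda_\theta$. Define
$$\Sigma=\sum_r(L/r)^\sigma\operatorname{av}_{B_L}\Phi_r,$$
where the sum runs over the $n$ dyadic values of $r$ with $2^{-n}L<128r\le L$.

If $Z\le\lambda_\theta$, Lemma 13 gives $\Sigma\le C(1+2^n\sqrt\theta)Z+\mathcal N$.

If $Z>\lambda_\theta$, use Proposition 5, and Lemma 9 with $R=L$ and $\ell=2^{-n}L$. They give $\Sigma\le CZ+C2^n\eta+\mathcal N$, and here $2^n\eta\le Z$.

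In both cases $\Sigma\le CZ+\mathcal N$, with $C$ independent of $n$. Now sum Lemma 8 over the $n$ values of $r$, and use (11):
$$nG_L\le C\,\mathbb E\Sigma+C2^nL^{\sigma-1}\le C_*\eta+o(1).$$
The constant $C_*$ does not depend on $n$ or $\eta$. Fix $n\ge2C_*$. Then there are $L_0,\beta_0$ such that the induction hypothesis implies $G_L\le\eta$ whenever $L>L_0$ and $\beta\ge\beta_0$. After increasing $\beta_0$, Lemma 6 gives $G_L\le\eta$ for $L\le L_0$. ∎

## 6. Proof of Theorem 1

Let $P$ be an ergodic $\infty$-state. By (10) with $\ell=r$, Lemma 6 and Proposition 11, $\limsup\mathbb E\Phi_r\le\eta'$ along dyadic $r$. Here $\eta'\to0$ as $\beta\to\infty$, uniformly in $P$.

**One orientation.** Define $\Phi_r^O$ like $\Phi_r$, using only crystals of orientation $O$. For fixed $r$ it is equicontinuous in $O$. For $R\ge r$,
$$\Phi_R^O(0)\ge\operatorname{av}_{B_R}\Phi_r^O-Cr/R .\tag{15}$$
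Minimize over $O$ and let $R\to\infty$. The ergodic theorem gives an orientation $O_r$ with $\mathbb E\Phi_r^{O_r}\le\eta'$. Let $O$ be a limit point of $O_r$ as $r\to\infty$. By (15) again, $\mathbb E\Phi_r^O\le\eta'$ for every $r$.

Let $\Lambda$, $K_j$ and $c_t$ be the lattice, wave vectors and crystals with this orientation.

**The phase.** The limits $m_j=\lim_r\operatorname{av}_{B_r}ue^{-iK_j\cdot x}$ exist almost surely, by the ergodic theorem applied to the product with a circle rotation. Moreover,
$$\lim_r\operatorname{av}_{B_r}(u-c_t)^2=\Big(\mathbb Eu^2-2\sum_j|m_j|^2\Big)+2\sum_j|m_j-e^{-iK_j\cdot t}|^2 .$$
The first bracket is nonnegative. The minimum over $t$ equals $\lim_r\Phi_r^O(0)$ and is translation invariant, so it is almost surely at most $\eta'$. Hence $|m_j|\ge1-\sqrt{\eta'}$. The limit in assertion 3 equals $\rho_0|m_j|$, so that assertion follows.

Define $t(X)\in\mathbb R^2/\Lambda$ by $e^{-iK_j\cdot t(X)}=m_j/|m_j|$ for $j=1,2$. Then
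$$\lim_r\operatorname{av}_{B_r}(u-c_{t(X)})^2\le C\eta'.$$
The map $t$ is tail measurable and satisfies $t(X+z)=t(X)+z$. So $t$ is uniformly distributed, and almost every conditional law $P^t$ is a Gibbs measure.

For each $z$, the law $P^{t+z}$ is the translate of $P^t$ for almost every $t$. By Fubini, we can choose a typical $t_0$ for which this holds for almost all $z$ and for all $z\in\Lambda$. Let $P_0$ be $P^{t_0}$ translated by $-t_0$. It is a $\Lambda$-periodic Gibbs measure, its translates average to $P$, and $P_t$ is carried by $\{t(X)=t\}$. This proves assertion 1.

**Occupation of sites.** Rotate so that $\Lambda$ is fixed, and let $\beta\to\infty$. Any weak limit of the measures $P_0$ is periodic, has density $\rho_0$ by Lemma 6, and satisfies $u=c_0$ almost surely. It is therefore carried by triangular lattices whose crystal is $c_0$. The only such lattice is $\Lambda$. This proves assertion 2. ∎

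## 7. Non-radial potentials in every dimension

Without rotation invariance a much shorter argument is available. It is an explicit, quantitative relative of Israel's method [14].

**Theorem 2.** *Let $d\ge1$ and $0<\sigma<1/2$. There are a cubic lattice $\Gamma$ and a bounded, continuous, even potential $\varphi(x)=O(|x|^{-d-\sigma})$ with the following property. For hard spheres with the additional potential $\varphi$, at $\mu=-\varphi(0)/2$ and all large $\beta$, every ergodic translation-invariant Gibbs measure is the average of mutually singular translates, indexed by $\mathbb R^d/\Gamma$, of a $\Gamma$-periodic Gibbs measure.*

*Proof.* Let $\rho_*$ be the maximal density of a hard-sphere configuration. Choose a periodic configuration with density close to $\rho_*$ and all distances greater than $1$, contained in $\Gamma=2^{-N}\mathbb Z^d$ for some $N$. Let $K_1,\dots,K_d$ be the standard reciprocal basis of $\Gamma$. With $L_j=2^{j^2}$, put
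$$\varphi(x)=-2\sum_{j\ge j_0}L_j^{-d-\sigma}\prod_{i=1}^d\Big(1-\frac{|x_i|}{L_j}\Big)_+\ \sum_{i=1}^d\cos K_i\cdot x .$$
Let $m_j\in\mathbb C^d$ have components $L_j^{-d}\sum_{x\in X\cap[0,L_j)^d}e^{-iK_i\cdot x}$. For stationary $P$ put $S_j(P)=\mathbb E|m_j|^2$. By convexity, $S_j$ is nonincreasing in $j$.

By the Gibbs variational principle [22], a stationary Gibbs measure $P$ minimizes
$$\beta^{-1}I(P)-\sum_{j\ge j_0}L_j^{-\sigma}S_j(P)$$
among stationary hard-core processes. Here $I\ge0$ is the specific relative entropy with respect to the unit Poisson process.

Small independent displacements of our periodic configuration, followed by a uniform shift, give a competitor with finite $I$ and all $S_j\ge(d-\frac14)\rho_*^2$. Hence $S_{j_0}(P)\ge(d-\frac12)\rho_*^2$ for large $\beta$.

Fix $j\ge j_0$, and let $y$ be $m_j$ rounded to a grid of mesh $1/L_j$. Build a second competitor $P'$ as follows. Sample $y$. Fill all grid cubes of side $L_j$ with independent samples of $X\cap[0,L_j)^d$ conditioned on $y$. Delete the particles within distance $1$ of the cube boundaries, and shift uniformly. Then:

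- $I(P')\le I(P)+CL_j^{-1}\log L_j$, by superadditivity of relative entropy, since $y$ takes $O(L_j^{2d})$ values.
- For $i<j$, $S_i(P')\ge S_i(P)-CL_i/L_j$, since a window of side $L_i$ meets a boundary layer with probability $O(L_i/L_j)$.
- For $i\ge j$, $S_i(P')\ge S_j(P)-C/L_j$, by Jensen's inequality given $y$, since $L_j\mathbb Z^d\subset\Gamma$.

Minimality of $P$ gives $L_{j+1}^{-\sigma}(S_j-S_{j+1})\le CL_{j-1}^{1-\sigma}/L_j$. That is,
$$S_j(P)-S_{j+1}(P)\le C\,2^{(4\sigma-2)j},$$
with $C$ independent of $j_0$ and of $\beta\ge1$. For large $j_0$ it follows that $\lim_jS_j>(d-1)\rho_*^2$.

If $P$ is ergodic, each component of $\lim_jm_j$ has constant modulus, at most $\rho_*$. So all $d$ components are nonzero. Their arguments define a tail-measurable equivariant map to $\mathbb R^d/\Gamma$, and we conclude as in Section 6. ∎

## References

1. A. Sütő, Phys. Rev. Lett. 95 (2005) 265501; *From bcc to fcc: interplay between oscillating long-range and repulsive short-range forces*, Phys. Rev. B 74 (2006) 104117.
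2. P. Buttà, J. L. Lebowitz, *Local mean field models of uniform to nonuniform density fluid–crystal transitions*, J. Phys. Chem. B 109 (2005).
3. X. Blanc, M. Lewin, *The crystallization conjecture: a review*, EMS Surv. Math. Sci. 2 (2015).
4. F. Theil, *A proof of crystallization in two dimensions*, Commun. Math. Phys. 262 (2006).
5. H. Cohn, A. Kumar, S. Miller, D. Radchenko, M. Viazovska, Ann. of Math. 196 (2022) 983.
6. OpenAI, *Universal optimality of the triangular lattice*, preprint, 2026.
7. C. B. Muratov, T. M. Simon, *Wigner crystallization in the plane*, arXiv:2612.00414.
8. H. Kunz, *The one-dimensional classical electron gas*, Ann. Phys. 85 (1974).
9. L. Bowen, R. Lyons, C. Radin, P. Winkler, Phys. Rev. Lett. 96 (2006) 025701.
10. A. T. Gaál, *Long range order in a hard disk model in statistical mechanics*, arXiv:1311.5523.
11. L. Bowen, M. Michelen, W. Perkins, arXiv:2607.23873.
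12. Q. He, I. Jauslin, J. Lebowitz, R. Peled, arXiv:2510.24825.
13. OpenAI, *A radial continuum phase transition with algebraic decay*, preprint, 2026.
14. R. B. Israel, *Existence of phase transitions for long-range interactions*, Commun. Math. Phys. 43 (1975); *Convexity in the Theory of Lattice Gases*, Princeton, 1979.
15. J. Fröhlich, C.-E. Pfister, Commun. Math. Phys. 81 (1981) 277.
16. T. Richthammer, *Translation-invariance of two-dimensional Gibbsian point processes*, Commun. Math. Phys. 274 (2007).
17. D. Ruelle, *Statistical Mechanics: Rigorous Results*, Benjamin, 1969.
18. G. Friesecke, R. D. James, S. Müller, Comm. Pure Appl. Math. 55 (2002) 1461.
19. F. W. Gehring, Acta Math. 130 (1973) 265.
20. F. L. Nazarov, St. Petersburg Math. J. 5 (1994) 663.
21. L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum*, Springer, 1953.
22. H.-O. Georgii, *The equivalence of ensembles for classical systems of particles*, J. Stat. Phys. 80 (1995).
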